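\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\dEPI}{\delta_{\mathsf{EPI},t}}
\newcommand{\dFI}{\delta_{\mathsf{FI},t}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{Stability of the Entropy Power Inequality\\ under a Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Poincar\'e inequality suffices for dimension-free stability of the entropy power inequality (EPI), for summands with different laws and arbitrary covariances. The Wasserstein estimate of Courtade, Fathi and Pananjady is shown to hold, with a better constant, when uniform log-concavity is replaced by a spectral gap. This answers their question. We also prove an affine-invariant estimate in relative entropy whose constant has the optimal order in all parameters. Finally, the deficit controls the distance from one summand to the Gaussians as soon as that summand has a spectral gap, whatever the other summand is, with an asymptotically sharp constant. The proofs use Stein kernels to perturb the score of the sum.
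\end{abstract}

\section{Introduction}

Consider independent random vectors $X\sim\mu$ and $Y\sim\nu$ in $\R^n$. We assume throughout that they have densities with finite entropy $h$. In terms of $N(\mu)=\frac1{2\pi e}e^{2h(\mu)/n}$, the entropy power inequality of Shannon and Stam \cite{shannon,stam} reads $N(\mu*\nu)\ge N(\mu)+N(\nu)$. It is equivalent \cite{lieb} to the nonnegativity, for all $t\in(0,1)$, of the deficit
\[
\dEPI(\mu,\nu):=h(\sqrt t\,X+\sqrt{1-t}\,Y)-t\,h(X)-(1-t)\,h(Y).
\]
The deficit vanishes exactly when $X$ and $Y$ are Gaussian with equal covariances.

Courtade, Fathi and Pananjady \cite{CFP} made this quantitative. Let $\Gamma$ be the set of centered Gaussian measures and $W_2$ the quadratic Wasserstein distance. They proved that if $\mu,\nu$ are centered and their densities satisfy $-\nabla^2\log f\succeq\eta\Id$, then
\begin{equation}\label{eq:CFP}
\dEPI(\mu,\nu)\ge\eta\,\frac{t(1-t)}2\inf_{\gamma_1,\gamma_2\in\Gamma}\Big(W_2^2(\mu,\gamma_1)+W_2^2(\nu,\gamma_2)+W_2^2(\gamma_1,\gamma_2)\Big).
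\end{equation}
They showed that some hypothesis is needed, and asked whether a spectral gap is enough. We show that it is. We then pass from $W_2$ to relative entropy, and determine how the constants depend on the spectral gap and on $t$.

We fix some notation. The deficit is invariant under translations, so measures with a first moment are taken to be centered. We write $\Sigma_\mu$ for the covariance matrix of $\mu$, $\gamma_B$ for the centered Gaussian measure with covariance $B$, and $D(\cdot\|\cdot)$ for relative entropy. We abbreviate
\[
\gamma=\gamma_{\Id},\qquad \gamma_\mu=\gamma_{\Sigma_\mu},\qquad \bar\Sigma=\tfrac12(\Sigma_\mu+\Sigma_\nu),\qquad \bar\gamma=\gamma_{\bar\Sigma}.
\]
The Poincar\'e constant $C_P(\mu)$, or inverse spectral gap, is the least $C$ such that $\Var_\mu\phi\le C\int|\nabla\phi|^2d\mu$ for all locally Lipschitz $\phi\in L^2(\mu)$. When it is finite, $\mu$ has moments of all orders and $\Sigma_\mu\preceq C_P(\mu)\Id$. Its affine-invariant version is
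\[
\sP(\mu):=C_P\big(\text{law of }\Sigma_\mu^{-1/2}X\big).
\]
It satisfies $\sP(\mu)\ge1$ and $C_P(\mu)\le\sP(\mu)\|\Sigma_\mu\|_{\rm op}$. The entropic distance from the pair $(\mu,\nu)$ to the cases of equality is
\[
\sD(\mu,\nu):=\inf_{\gamma_0\in\Gamma}\big(D(\mu\|\gamma_0)+D(\nu\|\gamma_0)\big)
=D(\mu\|\gamma_\mu)+D(\nu\|\gamma_\nu)+\log\frac{\det\bar\Sigma}{\sqrt{\det\Sigma_\mu\det\Sigma_\nu}},
\]
the infimum being attained at $\bar\gamma$. Both $\dEPI$ and $\sD$ are unchanged when the same invertible linear map is applied to $X$ and $Y$.

\subsection*{Organization}
Section \ref{sec:main} states the results, compares them with the literature and gives an example showing that they are sharp. Section \ref{sec:proofs} contains the proofs. Section \ref{sec:ext} treats more than two summands. An elementary integral inequality is proved in the Appendix.

\section{Main Results}\label{sec:main}

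\subsection{Stability of the EPI under a spectral gap}

\begin{theorem}\label{thm:W2}
If $C_P(\mu)\le C$ and $C_P(\nu)\le C$, then
\[
\dEPI(\mu,\nu)\ge\frac47\,\frac{t(1-t)}{C}\,\Big(W_2^2(\mu,\bar\gamma)+W_2^2(\nu,\bar\gamma)\Big).
\]
\end{theorem}

\begin{remark}
The condition $-\nabla^2\log f\succeq\eta\Id$ implies $C_P\le1/\eta$ \cite{BGL}. Since $4/7>1/2$ and $\gamma_1=\gamma_2=\bar\gamma$ is admissible in \eqref{eq:CFP}, Theorem \ref{thm:W2} contains \eqref{eq:CFP}.
\end{remark}

The corresponding estimate in relative entropy is affine-invariant. Its constant does not involve the covariance matrices.

\begin{theorem}\label{thm:ent}
If $\sP(\mu)\le P$ and $\sP(\nu)\le P$, then
\[
\dEPI(\mu,\nu)\ge\frac27\,\frac{t(1-t)}{P}\;\sD(\mu,\nu).
\]
\end{theorem}

To conclude that $\mu$ is nearly Gaussian, one needs no information about $\nu$.

\begin{theorem}\label{thm:one}
Let $\sP(\mu)<\infty$, and let $\nu$ be any probability measure with finite entropy. Then
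\begin{equation}\label{eq:one}
\dEPI(\mu,\nu)\ge\frac{t(1-t)}{1-t+t\,\sP(\mu)}\;D(\mu\|\gamma_\mu).
\end{equation}
\end{theorem}

In particular $\nu$ need not have any moments. The result transfers to Shannon's form of the inequality.

\begin{corollary}\label{cor:shannon}
Under the hypotheses of Theorem \ref{thm:one}, with $\theta=N(\mu)/(N(\mu)+N(\nu))$,
\[
N(\mu*\nu)\ge\big(N(\mu)+N(\nu)\big)\exp\Big(\frac2n\,\frac{\theta(1-\theta)}{1-\theta+\theta\,\sP(\mu)}\,D(\mu\|\gamma_\mu)\Big).
\]
\end{corollary}

The Kannan--Lov\'asz--Simonovits (KLS) conjecture was recently proved \cite{SZ,BKL,BK}: there is a universal constant $K$ such that $\sP(\mu)\le K$ for every log-concave $\mu$ in every dimension. We use this only in the next statement, which determines the deficit of every log-concave pair up to a factor depending on $t$ alone.

\begin{corollary}\label{cor:lc}
If $\mu$ and $\nu$ are log-concave, then
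\[
\frac{2\,t(1-t)}{7K}\,\sD(\mu,\nu)\le\dEPI(\mu,\nu)\le\sD(\mu,\nu).
\]
If $\mu$ is log-concave and $\nu$ is arbitrary, then $\dEPI(\mu,\nu)\ge K^{-1}t(1-t)\,D(\mu\|\gamma_\mu)$.
\end{corollary}

\subsection{Relation to Prior Work}

Consider first the case where $\mu=\nu$ is isotropic, $t=1/2$ and $P=C_P(\mu)$. In dimension one, Ball, Barthe and Naor \cite{BBN} bounded the deficit from below by $D(\mu\|\gamma)/(2+2P)$, and Johnson and Barron \cite{JB} obtained the constant $1/(1+2P)$. Ball and Nguyen \cite{BN} treated log-concave measures in $\R^n$. Without log-concavity, Deng, Wang and Xu \cite{DWX} obtained a constant depending on $n$. Very recently Maitre \cite{maitre} reached $1/(1+2P)$ in every dimension, as part of an entropic central limit theorem for i.i.d.\ sums. So this special case of our theorems is not new. In it, \eqref{eq:one} gives the Ball--Barthe--Naor constant. Section \ref{sec:ext} recovers Maitre's slightly better constant and extends his theorem to summands with different laws.

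For two different non-Gaussian laws, the dimension-free estimates in $W_2$ or relative entropy that we know of all assume log-concavity. Bizeul \cite{bizeul} proved that isotropic log-concave measures with Poincar\'e constants at most $P$ satisfy
\[
\dEPI(\mu,\nu)\ge\frac{t(1-t)}{4P}\big(D(\mu\|\gamma)+D(\nu\|\gamma)\big).
\]
Applying \eqref{eq:one} to each measure in turn improves $4P$ to $P+1$, and requires neither log-concavity nor equal covariances if each measure is compared with its own Gaussian.

Unequal covariances were handled by Eldan and Mikulincer \cite{EM}. For log-concave measures with $\bar\Sigma=\Id$ they showed that
\[
\dEPI(\mu,\nu)\ge c\,t(1-t)\left(\frac{\min\{\sigma_\mu^2,\sigma_\nu^2\}}{\max\{C_P(\mu)/\sigma_\mu^2,\;C_P(\nu)/\sigma_\nu^2\}}\right)^{3}\sD(\mu,\nu),
\]
where $\sigma_\mu^2$ is the least eigenvalue of $\Sigma_\mu$. This constant degenerates for ill-conditioned covariances, even for Gaussians, so the KLS theorem does not make it universal. They suggested that the dependence on least eigenvalues could be improved. Theorem \ref{thm:ent} removes that dependence, removes log-concavity, and lowers the power of the Poincar\'e constant from three to one. When $\nu=\gamma$, an estimate under a spectral gap alone was already available; see \cite{EM} and the improved logarithmic Sobolev inequality of \cite{FIL}.

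Qualitative stability, in weaker metrics, is known under very mild assumptions \cite{EGK}. We are not aware of an earlier dimension-free estimate like Theorem \ref{thm:one}, in which one summand is unrestricted.

\subsection{Sharpness of the Constants: An Example}

Let $\kappa_2(t,P)$ and $\kappa_3(t,P)$ be the largest constants that can multiply $\sD(\mu,\nu)$ in Theorem \ref{thm:ent} and $D(\mu\|\gamma_\mu)$ in Theorem \ref{thm:one}, when the relevant normalized Poincar\'e constants are at most $P$. As in \cite{CFP}, a mixture of two Gaussians provides the obstruction.

\begin{proposition}\label{prop:sharp}
In every dimension, for all $t\in(0,1)$ and $P>1$,
\[
\kappa_2(t,P)\le\frac{\min\{t,1-t\}}{2P-1},\qquad \kappa_3(t,P)\le\min\Big\{t,\frac{1-t}{P-1}\Big\}.
\]
\end{proposition}

Thus the constant in Theorem \ref{thm:ent} is within a factor $7$ of optimal for all $t$ and $P>1$. The constant in \eqref{eq:one} equals $\big(\frac1t+\frac P{1-t}\big)^{-1}$. It is within a factor $3$ of $\kappa_3$ for all $t$ and $P\ge2$, and its ratio to $\kappa_3$ tends to $1$ as $P\to\infty$ with $t$ fixed, or as $t\to0$ with $P$ fixed.

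\begin{proof}
By taking products we may assume $n=1$. For $\epsilon\in(0,1)$ put $p=1/P$ and $\mu=p\gamma+(1-p)\gamma_{\epsilon^2}$. Applying the Gaussian Poincar\'e inequality to the odd extension of $\phi-\phi(0)$ from each half-line gives
\[
\int(\phi-\phi(0))^2d\gamma_{\sigma^2}\le\sigma^2\int(\phi')^2d\gamma_{\sigma^2}.
\]
Averaging over the two components shows that $C_P(\mu)\le1$. The variance of $\mu$ is at least $p$, so $\sP(\mu)\le P$.

Let $\ell=\log(1/\epsilon)\to\infty$. The entropy of a two-component mixture is within $\log2$ of the average entropy of its components. Hence $h(\mu)=-(1-p)\ell+O(1)$ and $D(\mu\|\gamma_\mu)=(1-p)\ell+O(1)$.

For $\nu=\gamma$ the sum has entropy $O(1)$, so $\dEPI(\mu,\nu)=t(1-p)\ell+O(1)$. For $\nu=\gamma_{\epsilon^2}$ the sum has entropy $-(1-p)\ell+O(1)$, so
\[
\dEPI(\mu,\nu)=(1-t)p\,\ell+O(1),\qquad \sD(\mu,\nu)=(2-p)\ell+O(1).
\]
Take ratios, and use $\kappa_2(t,P)=\kappa_2(1-t,P)$.
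\end{proof}

\begin{remark}
For $\mu=\gamma$ and $\nu=\gamma_{(1-\epsilon)^2}$ on $\R$, the deficit is asymptotic to $t(1-t)\epsilon^2$ and $W_2^2(\mu,\bar\gamma)+W_2^2(\nu,\bar\gamma)$ to $\epsilon^2/2$. So the number $4/7$ in Theorem \ref{thm:W2} cannot be raised above $2$. We do not determine the exact optimal constants for given $t$ and $P$.
\end{remark}

\section{Discussion and Proofs}\label{sec:proofs}

We prove stability for the Fisher information inequality and then integrate along the heat flow. The score of a sum is a projection of a combination of the individual scores. Subtracting from that combination any vector whose projection is zero gives an upper bound on the Fisher information of the sum. This variational viewpoint goes back to \cite{BBN}, and the use of projections to \cite{JB}. We build the vectors to subtract from the Stein kernels constructed in \cite{CFPstein}. These kernels need not be symmetric, and the argument works in $\R^n$ because they are only ever paired with a Hessian. Symmetry of the Hessian plays a similar role in \cite{maitre}. The main new ingredient is the matrix inequality \eqref{eq:kernel}, whose free parameter $L$ lets us handle unequal covariances and unequal Fisher informations.

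Call a measure \emph{smoothed} if it is the convolution of a centered measure of finite variance with some $\gamma_{s\Id}$, $s>0$. A smoothed measure $\mu$ has a smooth positive density $f$, and its score $u=-\nabla\log f(X)$ is square integrable. Integration by parts gives $\EE[\phi(X)u]=\EE\nabla\phi(X)$ for $\phi\in C_c^\infty$. By a cutoff, $\EE u=0$ and $\EE uX^\top=\Id$. Set
\[
J_\mu=\EE uu^\top,\qquad R_\mu=\Sigma_\mu-J_\mu^{-1}.
\]
The vector $X-J_\mu^{-1}u$ is uncorrelated with $u$ and has covariance $R_\mu$. In particular $R_\mu\succeq0$, that is, $J_\mu\succeq\Sigma_\mu^{-1}$.

For a random vector $V$, let $\mathcal G(V)$ be the closure in $L^2$ of $\{\nabla\phi(V):\phi\in C_c^\infty(\R^n)\}$. It contains $\nabla\psi(V)$ for every smooth $\psi$ such that $\nabla\psi(V)\in L^2$. To see this, replace $\psi$ by the bounded function $k\tanh(\psi/k)$, multiply by a smooth cutoff $\zeta(x/r)$, and let $r\to\infty$ and then $k\to\infty$.

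\begin{lemma}\label{lem:kernel}
Let $\mu$ be smoothed with $C_P(\mu)\le C$. There is a square integrable random matrix $\tau_\mu$, which is a function of $X$, such that $\EE\tau_\mu=\Sigma_\mu$ and
\begin{equation}\label{eq:stein}
\EE\langle\tau_\mu\xi,\nabla\phi(X)\rangle=\EE[\langle\xi,X\rangle\phi(X)]\qquad(\xi\in\R^n,\ \phi\in C_c^\infty).
\end{equation}
For every symmetric matrix $L$,
\begin{equation}\label{eq:kernel}
\EE(\tau_\mu-L)^\top(\tau_\mu-L)\preceq C\,(\Sigma_\mu-2L+LJ_\mu L).
\end{equation}
Moreover, if $L=J_\mu^{-1}+cR_\mu$ with $0\le c\le1$, then
\begin{equation}\label{eq:kernel2}
\EE(\tau_\mu-L)^\top(\tau_\mu-L)\preceq C\,R_\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be a centered square integrable function of $X$. By the Poincar\'e inequality, the functional $\nabla\phi(X)\mapsto\EE[g\,\phi(X)]$ has norm at most $\sqrt C\|g\|_2$. It is therefore represented by a unique $Tg\in\mathcal G(X)$. The map $T$ is linear and $\EE|Tg|^2\le C\,\EE g^2$.

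Define $\tau_\mu\xi=T\langle\xi,X\rangle$. This gives \eqref{eq:stein}, and taking for $\phi$ cutoffs of linear functions gives $\EE\tau_\mu=\Sigma_\mu$. Every constant vector $\xi'$ lies in $\mathcal G(X)$, and integration by parts shows that $T\langle\xi',u\rangle=\xi'$. Hence
\[
(\tau_\mu-L)\xi=T\langle\xi,X-Lu\rangle .
\]
Since $X-Lu$ has covariance $\Sigma_\mu-2L+LJ_\mu L$, we obtain \eqref{eq:kernel}.

For $c=0$, \eqref{eq:kernel2} is \eqref{eq:kernel} with $L=J_\mu^{-1}$. As $\EE(\tau_\mu-J_\mu^{-1})=R_\mu$, passing from $0$ to $c$ subtracts $(2c-c^2)R_\mu^2\succeq0$ from the left side.
\end{proof}

Now let $\mu,\nu$ be smoothed, and let $u,v$ be the scores of $X,Y$. Put
\[
a=\sqrt t,\qquad b=\sqrt{1-t},\qquad S=aX+bY,\qquad U=au+bv.
\]
The law $\rho$ of $S$ is smoothed, and we denote the score of $S$ by $w$. The deficit in the Fisher information inequality is
\[
\dFI(\mu,\nu):=t\tr J_\mu+(1-t)\tr J_\nu-\tr J_\rho=\EE|U|^2-\EE|w|^2 .
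\]
Call a square integrable random vector \emph{null} if it is orthogonal to $\mathcal G(S)$.

\begin{lemma}\label{lem:null}
For every null $\Phi$,
\begin{equation}\label{eq:var}
\dFI(\mu,\nu)\ge2\,\EE\langle U,\Phi\rangle-\EE|\Phi|^2 .
\end{equation}
The vector $L(bu-av)$ is null for every constant matrix $L$. The vector $a\tau_\mu v-bX$ is null if $C_P(\mu)<\infty$, and $b\tau_\nu u-aY$ is null if $C_P(\nu)<\infty$.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty$ and $H=\nabla^2\phi(S)$. Integrating by parts in one variable with the other held fixed,
\[
\EE\langle Lu,\nabla\phi(S)\rangle=a\,\EE\tr(LH),\qquad \EE\langle Lv,\nabla\phi(S)\rangle=b\,\EE\tr(LH).
\]
So $L(bu-av)$ is null. Taking $L=\Id$ also gives $\EE\langle U,\nabla\phi(S)\rangle=\EE\tr H=\EE\langle w,\nabla\phi(S)\rangle$. Since $w\in\mathcal G(S)$, it follows that $w$ is the orthogonal projection of $U-\Phi$ onto $\mathcal G(S)$ for every null $\Phi$. Thus $\EE|w|^2\le\EE|U-\Phi|^2$, which is \eqref{eq:var}.

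Next, integrate by parts in $Y$ with $X$ fixed, and apply \eqref{eq:stein} to $x\mapsto\partial_i\phi(ax+bY)$ with $Y$ fixed. This gives, respectively,
\[
\EE\langle\tau_\mu v,\nabla\phi(S)\rangle=b\,\EE\sum_{i,j}(\tau_\mu)_{ji}H_{ij},\qquad
\EE\langle X,\nabla\phi(S)\rangle=a\,\EE\sum_{i,j}(\tau_\mu)_{ji}H_{ji}.
\]
As $H$ is symmetric, $a\tau_\mu v-bX$ is null. It is square integrable by independence. The last claim follows by exchanging $X$ and $Y$.
\end{proof}

\subsection{Stability of the Fisher information inequality}

\begin{proposition}\label{prop:one}
Let $\mu,\nu$ be smoothed, with $C_P(\mu)\le C$ and $\Sigma_\mu\preceq\Lambda\Id$. Then
\[
\dFI(\mu,\nu)\ge\frac{t(1-t)}{tC+(1-t)\Lambda}\,\big(\tr(\Sigma_\mu J_\mu)-n\big).
\]
\end{proposition}

\begin{proof}
Write $R=R_\mu$ and
\[
x=\tr(RJ_\mu)=\tr(\Sigma_\mu J_\mu)-n,\qquad y=\tr(RJ_\nu).
\]
We have no control on $y$, and we choose the parameters so that it cancels. Let
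\[
\kappa=\frac1{a^2C+b^2\Lambda},\qquad c=1-\frac{\kappa a^2C}2\in[0,1],\qquad L=J_\mu^{-1}+cR .
\]
By Lemma \ref{lem:null}, the vector
\[
\Phi=b(Lu-X)+a(\tau_\mu-L)v
\]
is null. Its first term is a centered function of $X$, and its second term has mean zero given $X$. Since $\Sigma_\mu-L=(1-c)R$,
\[
\EE\langle U,\Phi\rangle=ab\big(\tr(LJ_\mu)-n+\tr((\Sigma_\mu-L)J_\nu)\big)=ab\big(cx+(1-c)y\big).
\]
By independence and \eqref{eq:kernel2}, $\EE|(\tau_\mu-L)v|^2\le Cy$. The decomposition $Lu-X=cRu-(X-J_\mu^{-1}u)$ is orthogonal, so
\[
\EE|Lu-X|^2\le\tr(R+RJ_\mu R)=\tr\big(\Sigma_\mu^2(J_\mu-\Sigma_\mu^{-1})\big)\le\Lambda x .
\]
Therefore $\EE|\Phi|^2\le b^2\Lambda x+a^2Cy$. Applying \eqref{eq:var} to $ab\kappa\Phi$ yields
\[
\dFI(\mu,\nu)\ge a^2b^2\kappa\Big((2c-\kappa b^2\Lambda)\,x+\big(2(1-c)-\kappa a^2C\big)\,y\Big)=a^2b^2\kappa\,x.\qedhere
\]
\end{proof}

The second estimate compares the covariance of each measure with the Fisher information of the other. Define
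\[
\mathcal K:=\tr(\Sigma_\mu J_\nu)+\tr(\Sigma_\nu J_\mu)-2n .
\]

\begin{proposition}\label{prop:cross}
Let $\mu,\nu$ be smoothed, with $C_P(\mu),C_P(\nu)\le C$. Then $\dFI(\mu,\nu)\ge\frac{2t(1-t)}{3C}\,\mathcal K$.
\end{proposition}

\begin{proof}
Let $F=\tau_\nu u-X$ and $G=\tau_\mu v-Y$. By Lemma \ref{lem:null}, $\Phi=bF+aG$ is null. Since $\EE[F|Y]=0$ and $\EE[G|X]=0$,
\[
\EE\langle U,\Phi\rangle=ab\big(\EE\langle u,F\rangle+\EE\langle v,G\rangle\big)=ab\,\mathcal K .
\]
The decomposition $F=(\tau_\nu-J_\mu^{-1})u-(X-J_\mu^{-1}u)$ is orthogonal. For its first term we apply \eqref{eq:kernel} to $\nu$, with $L=J_\mu^{-1}$. For the second we use $J_\nu\succeq\Sigma_\nu^{-1}\succeq C^{-1}\Id$. This gives
\begin{align*}
\EE|F|^2&\le C\tr\big((\Sigma_\nu-2J_\mu^{-1}+J_\mu^{-1}J_\nu J_\mu^{-1})J_\mu\big)+\tr R_\mu\\
&\le C\big(\tr(\Sigma_\nu J_\mu)-2n+\tr(J_\mu^{-1}J_\nu)\big)+C\tr(R_\mu J_\nu)=C\mathcal K .
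\end{align*}
In the same way $\EE|G|^2\le C\mathcal K$.

To bound $\EE\langle F,G\rangle$, put $A_\mu=\tau_\mu-\Sigma_\mu$ and $A_\nu=\tau_\nu-\Sigma_\nu$. By \eqref{eq:kernel2} with $c=1$,
\begin{equation}\label{eq:pair}
\EE|A_\nu u|^2+\EE|A_\mu v|^2\le C\tr(R_\nu J_\mu+R_\mu J_\nu)\le C\mathcal K .
\end{equation}
The last step holds because $\tr(J_\nu^{-1}J_\mu)+\tr(J_\mu^{-1}J_\nu)\ge2n$. Both $A_\nu u$ and $A_\mu v$ have mean zero given $X$, and also given $Y$. Moreover $F-A_\nu u$ is a centered function of $X$, and $G-A_\mu v$ is a centered function of $Y$. Hence
\[
\EE\langle F,G\rangle=\EE\langle A_\nu u,A_\mu v\rangle\le\tfrac12C\mathcal K,
\]
and so $\EE|\Phi|^2\le(1+ab)C\mathcal K\le\frac32C\mathcal K$. Now apply \eqref{eq:var} to $\frac{2ab}{3C}\Phi$.
\end{proof}

We combine the two propositions by means of the quantity
\[
\mathcal J(\mu,\nu):=\tr\big(\bar\Sigma(J_\mu+J_\nu)\big)-2n=\tfrac12\Big(\mathcal K+\big(\tr(\Sigma_\mu J_\mu)-n\big)+\big(\tr(\Sigma_\nu J_\nu)-n\big)\Big).
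\]
If $C_P(\mu),C_P(\nu)\le C$, Proposition \ref{prop:one} applies with $\Lambda=C$ to both $(\mu,\nu,t)$ and $(\nu,\mu,1-t)$. Since $\frac12(\frac32+1+1)=\frac74$, we get
\begin{equation}\label{eq:master}
\mathcal J(\mu,\nu)\le\frac{7C}{4t(1-t)}\,\dFI(\mu,\nu).
\end{equation}

\subsection{Proofs of Theorems \ref{thm:ent} and \ref{thm:one}}

Write $\mu_s=\mu*\gamma_{s\Id}$. Poincar\'e constants are subadditive under convolution, so $C_P(\mu_s)\le C_P(\mu)+s$. For a measure with finite variance and finite entropy, de Bruijn's identity \cite{stam,CS} states that
\[
h(\mu_r)-h(\mu)=\frac12\int_0^r\tr J_{\mu_s}\,ds .
\]
Also $h(\mu_r)-\frac n2\log(2\pi er)\to0$ as $r\to\infty$. The heat flow commutes with the operation $(X,Y)\mapsto aX+bY$. Therefore, for $\mu,\nu$ of finite variance,
\begin{equation}\label{eq:debruijn}
\dEPI(\mu,\nu)=\frac12\int_0^\infty\dFI(\mu_s,\nu_s)\,ds,\qquad
h(\gamma)-h(\mu)=\frac12\int_0^\infty\Big(\tr J_{\mu_s}-\frac n{1+s}\Big)ds .
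\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
By affine invariance we may assume $\bar\Sigma=\Id$. Then $\Sigma_\mu,\Sigma_\nu\preceq2\Id$, so $\mu_s$ and $\nu_s$ have Poincar\'e constants at most $2P+s\le2P(1+s)$. The average of their covariances is $(1+s)\Id$. By \eqref{eq:debruijn} and \eqref{eq:master},
\[
\sD(\mu,\nu)=2h(\gamma)-h(\mu)-h(\nu)=\frac12\int_0^\infty\frac{\mathcal J(\mu_s,\nu_s)}{1+s}\,ds\le\frac{7P}{2t(1-t)}\,\dEPI(\mu,\nu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
By affine invariance we may assume $\Sigma_\mu=\Id$, so that $C_P(\mu)=P:=\sP(\mu)$. Suppose first that $\nu$ has finite variance. Proposition \ref{prop:one}, with $\Lambda=1+s$ and $C=P(1+s)$, gives
\[
\dFI(\mu_s,\nu_s)\ge\frac{t(1-t)}{1-t+tP}\Big(\tr J_{\mu_s}-\frac n{1+s}\Big).
\]
Integrating and using \eqref{eq:debruijn} proves \eqref{eq:one}.

In general, write $\nu=q\nu'+(1-q)\nu''$, where $\nu'$ is $\nu$ conditioned on a large ball. Let $\rho,\rho',\rho''$ be the corresponding laws of $aX+bY$. Each is a mixture of translates of the law of $aX$. By concavity of $-x\log x$, their entropies are well defined in $[h(aX),+\infty]$, and
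\[
h(\rho)\ge q\,h(\rho')+(1-q)\,h(aX).
\]
Bound $h(\rho')$ from below by \eqref{eq:one} for the pair $(\mu,\nu')$. As the ball grows, $q\to1$, and $h(\nu')\to h(\nu)$ by dominated convergence. This gives \eqref{eq:one} for $(\mu,\nu)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:W2}}

We need to bound $W_2$ by an integral of Fisher informations. We follow the argument of Otto and Villani \cite{OV} and, as in \cite{FIL}, use the faster decay provided by a spectral gap. Working one coordinate at a time makes the constant independent of the eigenvalues of the target covariance.

\begin{lemma}\label{lem:W2}
Let $C_P(\mu)\le1$ and $0\prec B\preceq\Id$, and put $B_s=B+s\Id$. Then
\[
W_2^2(\mu,\gamma_B)\le\frac12\int_0^\infty\frac{\tr(B_sJ_{\mu_s})+\tr(B_s^{-1}\Sigma_{\mu_s})-2n}{1+s}\,ds .
\]
\end{lemma}

\begin{proof}
Choose orthonormal coordinates in which $B=\operatorname{diag}(\beta_1,\dots,\beta_n)$. Let $X_s\sim\mu_s$ be a Brownian motion started at $X$, and let $f_s$ be its density. Define
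\[
u_s=-\nabla\log f_s,\qquad g_s(x)=B_su_s(x)-x,\qquad m_i(s)=(1+s)\,\EE\,g_{s,i}(X_s)^2 .
\]
The vector $g_s(X_s)$ is centered, and the numerator in the statement equals $\EE\langle B_s^{-1}g_s(X_s),g_s(X_s)\rangle$.

\emph{Step 1: each $m_i$ is nonincreasing.} For $0<s<r$, differentiating the convolution $f_r=f_s*\gamma_{(r-s)\Id}$ in each of its two factors gives
\[
\EE[u_s(X_s)|X_r]=u_r(X_r),\qquad \EE[X_s|X_r]=X_r-(r-s)u_r(X_r).
\]
Thus $\EE[g_s(X_s)|X_r]=g_r(X_r)$. Klartag and Ordentlich \cite[Theorem 1.1]{KO} proved that if $V$ has Poincar\'e constant at most $C$ and $Z\sim\gamma$ is independent of $V$, then
\[
\Var\big(\EE[\psi(V)\,|\,V+\sqrt\lambda\,Z]\big)\le\frac C{C+\lambda}\Var\psi(V)
\]
for all $\lambda>0$ and all $\psi$ with $\psi(V)\in L^2$. Taking $V=X_s$, $C=1+s$ and $\lambda=r-s$ gives $m_i(r)\le m_i(s)$.

\emph{Step 2: a coupling.} The heat equation can be written as $\partial_sf_s+\operatorname{div}(\frac12u_sf_s)=0$. The field $u_s(x)$ is smooth in $(s,x)$ for $s>0$, and $\EE|u_s(X_s)|^2\le n/s$. Fix $0<s_0<s_1$. By \cite[Proposition 8.1.8]{AGS}, the equation $\dot\xi_s=\frac12u_s(\xi_s)$ with $\xi_{s_0}\sim\mu_{s_0}$ almost surely has a solution on $[s_0,s_1]$, and $\xi_s\sim\mu_s$. The process $\zeta_s=(BB_s^{-1})^{1/2}\xi_s$ satisfies
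\[
\dot\zeta_{s,i}=\frac{\sqrt{\beta_i}}{2(\beta_i+s)^{3/2}}\,g_{s,i}(\xi_s).
\]
We apply Minkowski's integral inequality in each coordinate, and then Lemma \ref{lem:scalar} of the Appendix, which Step 1 allows:
\[
\EE|\zeta_{s_1}-\zeta_{s_0}|^2\le\sum_i\Big(\int_0^\infty\frac{\sqrt{\beta_i\,m_i(s)}\;ds}{2(\beta_i+s)^{3/2}(1+s)^{1/2}}\Big)^2\le\frac12\sum_i\int_0^\infty\frac{m_i(s)\,ds}{(\beta_i+s)(1+s)^2}.
\]
The last expression is the right side in the statement. Finally, $\zeta_s$ has the law of $(BB_s^{-1})^{1/2}(X+\sqrt s\,Z)$. This law converges in $W_2$ to $\mu$ as $s\to0$ and to $\gamma_B$ as $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W2}]
By scaling we may assume $C=1$, and then $\bar\Sigma\preceq\Id$. Apply Lemma \ref{lem:W2} to $\mu$ and to $\nu$ with $B=\bar\Sigma$. Since $\Sigma_{\mu_s}+\Sigma_{\nu_s}=2B_s$, the two numerators add up to $\mathcal J(\mu_s,\nu_s)$. Using \eqref{eq:master} with $C=1+s$, and then \eqref{eq:debruijn},
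\[
W_2^2(\mu,\bar\gamma)+W_2^2(\nu,\bar\gamma)\le\frac12\int_0^\infty\frac{\mathcal J(\mu_s,\nu_s)}{1+s}\,ds\le\frac7{4t(1-t)}\,\dEPI(\mu,\nu).\qedhere
\]
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:shannon}]
Apply Theorem \ref{thm:one} with $t=\theta$ to $X/\sqrt\theta$ and $Y/\sqrt{1-\theta}$. Both vectors have entropy power $N(\mu)+N(\nu)$, and $\sP(\mu)$ and $D(\mu\|\gamma_\mu)$ are scale invariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lc}]
The lower bounds follow from Theorems \ref{thm:ent} and \ref{thm:one} with $\sP\le K$. For the upper bound, let $\rho$ be the law of $aX+bY$. Since $\Sigma_\rho=t\Sigma_\mu+(1-t)\Sigma_\nu$,
\[
\dEPI(\mu,\nu)=tD(\mu\|\bar\gamma)+(1-t)D(\nu\|\bar\gamma)-D(\rho\|\bar\gamma)\le\sD(\mu,\nu).\qedhere
\]
\end{proof}

\section{Extensions}\label{sec:ext}

The same null vectors apply to longer sums. For identically distributed summands, the next result is due to Johnson and Barron \cite{JB} when $n=1$ and to Maitre \cite{maitre} in general.

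\begin{proposition}
Let $X_1,\dots,X_m$, $m\ge2$, be independent and isotropic, with laws $\mu^{(i)}$ satisfying $C_P(\mu^{(i)})\le P$. Then the law $\rho$ of $S=m^{-1/2}\sum_iX_i$ satisfies
\[
D(\rho\|\gamma)\le\frac{2P}{m-1+2P}\cdot\frac1m\sum_{i=1}^mD(\mu^{(i)}\|\gamma).
\]
\end{proposition}

\begin{proof}
Assume first that the laws are smoothed, with scores $u_i$ and Stein kernels $\tau_i$. Put $p_i=u_i-X_i$, $A_i=\tau_i-\Id$ and $I_i=\EE|p_i|^2=\tr J_{\mu^{(i)}}-n$. The computation in Lemma \ref{lem:null}, with the other summands held fixed, shows that $\tau_iu_j-X_i$ and $u_i-u_j$ are orthogonal to $\mathcal G(S)$ for $i\ne j$. So is their sum $A_iu_j+p_i$. As before, the score $w$ of $S$ is the projection of $m^{-1/2}\sum_iu_i$ onto $\mathcal G(S)$, and $S\in\mathcal G(S)$. Hence, for every real $\theta$, $w-S$ is the projection of
\[
\frac1{\sqrt m}\Big((1-\theta)\sum_ip_i-\frac\theta{m-1}\sum_{i<j}(A_iu_j+A_ju_i)\Big).
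\]
The terms of these sums are mutually orthogonal. By \eqref{eq:pair}, $\EE|A_iu_j+A_ju_i|^2\le2P(I_i+I_j)$. Therefore
\[
\tr J_\rho-n=\EE|w-S|^2\le\Big((1-\theta)^2+\frac{2P\theta^2}{m-1}\Big)\frac1m\sum_iI_i .
\]
The minimum of the bracket over $\theta$ is $2P/(m-1+2P)$.

In general, apply this inequality to $(X_i+\sqrt s\,Z_i)/\sqrt{1+s}$, with $Z_i\sim\gamma$ independent. These vectors are smoothed and isotropic, with Poincar\'e constants at most $P$. Divide by $2(1+s)$ and integrate, using \eqref{eq:debruijn}.
\end{proof}

\appendix
\section{An integral inequality for monotone functions}

\begin{lemma}\label{lem:scalar}
If $0<\beta\le1$ and $m:(0,\infty)\to[0,\infty)$ is nonincreasing, then
\[
\Big(\int_0^\infty\frac{\sqrt{\beta\,m(s)}\;ds}{2(\beta+s)^{3/2}(1+s)^{1/2}}\Big)^2\le\int_0^\infty\frac{m(s)\,ds}{2(\beta+s)(1+s)^2}.
\]
\end{lemma}

\begin{proof}
Put $z=\sqrt\beta$ and
\[
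k_1(s)=\frac z{2(1+z)(\beta+s)^{3/2}(1+s)^{1/2}},\qquad k_2(s)=\frac1{2(\beta+s)(1+s)^2}.
\]
Then $\int k_1=(1+z)^{-2}$, so by the Cauchy--Schwarz inequality the left side is at most $\int k_1m$. It remains to show $\int k_1m\le\int k_2m$, and we may assume that the latter is finite.

The ratio $k_2/k_1=\frac{1+z}z(\beta+s)^{1/2}(1+s)^{-3/2}$ equals $1+z$ at $s=0$ and tends to $0$ at infinity. Its derivative has the sign of $1-3\beta-2s$. So $k_2-k_1$ changes sign exactly once, from positive to negative, at some point $s_*$. Since $m$ is nonincreasing,
\[
\int(k_2-k_1)\,m\ge m(s_*)\int(k_2-k_1).
\]
If $\beta=1$, then $\int k_2=\frac14=\int k_1$. If $\beta<1$, the bound $-2\log z\ge2(1-z)+(1-z)^2$ gives
\[
\int k_2=\frac{-2\log z-1+z^2}{2(1-z^2)^2}\ge\frac{(1-z)^2}{(1-z^2)^2}=\int k_1.\qedhere
\]
\end{proof}

\end{document}
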